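\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\so}{\mathfrak{so}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ft}{\mathcal{F}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

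\begin{document}

\title[The orthogonal Gan--Gross--Prasad trace formula]{On the orthogonal Gan--Gross--Prasad trace formula: Hecke correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fundamental Lemma for the full spherical Hecke algebras in the relative trace formula that Mao and Wan have proposed for the Gan--Gross--Prasad conjecture on $\SO_{2n+1}\times\SO_{2n}$. The result holds for every $n$, for all regular orbits, and over every $p$-adic field with $p$ odd. On the orthogonal groups the distributions are attached to the Gross--Prasad period. On $\GL_{2n}\times\GL_{2n}$ they are attached to a Shalika period, a Rankin--Selberg period and a pair of exceptional representations of the double cover. Mao and Wan established the matching for the unit elements and left the general case open. We show that the matching of orbital integrals commutes with the standard gamma factors of the two groups.
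\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves a Fundamental Lemma comparing distributions on $\SO_{2n+1}\times \SO_{2n}$ with distributions on $\GL_{2n}\times\GL_{2n}$. Let $F$ be a $p$-adic field with $p$ odd. The standard representations of the $L$-groups give homomorphisms from the spherical Hecke algebra of $\GL_{2n}(F)$ to those of the two orthogonal groups. We show that functions which correspond under these homomorphisms have the same regular orbital integrals.

The statement is local, but its interest comes from a global problem. Gross and Prasad \cite{GP} conjectured that the period of cusp forms on $\SO_{2n+1}\times\SO_{2n}$ over the diagonal $\SO_{2n}$ detects the non-vanishing of a central Rankin--Selberg $L$-value, and Ichino and Ikeda \cite{II} refined this to an exact formula. The analogous problem for unitary groups was solved by means of the relative trace formula of Jacquet and Rallis \cite{JR}. For orthogonal groups, Krishna \cite{Kr} studied a comparison of this kind in rank one. Recently Mao and Wan \cite{MW1} unfolded the two trace formulas in every rank, matched their regular orbits, and proved the Fundamental Lemma for the unit elements when the residue field has more than three elements. They list the extension to the full spherical Hecke algebras among the steps that remain \cite[\S1.4, item (2)]{MW1}.

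This step matters more here than in the unitary case. There one can separate automorphic representations using only the places that split in the quadratic extension, where the comparison is elementary. (The unitary statement for the full Hecke algebra was later proved by Leslie \cite{Le}.) The orthogonal comparison has no such places. We supply the missing step in Theorem~\ref{thm main}. We do not treat the singular orbits or the spectral expansions.

We do not evaluate the orbital integrals. Instead we use the standard gamma factor, viewed as a Laurent series in $q^{-s}$ whose coefficients, together with the center, generate the Hecke algebra. It suffices to show that this series preserves matching. On an orthogonal group, the doubling method expresses its action, after a Cayley transform, through Fourier transforms on the Lie algebra. On $\GL_{2n}$ we obtain an expression of the same shape, in which the Fourier transform is replaced by a Weyl element acting on an exceptional representation. We then show that these two operators correspond. All identities hold coefficient by coefficient, so no estimates for orbital integrals are needed.

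Several ingredients come from earlier work. The even and odd Lie algebra models, their partial Fourier transforms, and the proof for the unit elements are due to Mao and Wan \cite{MW1}, following Beuzart-Plessis \cite{BP}. We include proofs, because we need these results with one fixed normalization of signs. The inductive passage from partial to full Fourier transforms follows Zhang \cite{Z}. The idea of reaching a whole Hecke algebra through gamma factors was used by Mao and Wan for two comparisons of Kloosterman integrals \cite{MW2,MW3}. Our contribution is the pair of functional equations for $\GL_{2n}$ in Section~\ref{sec GL} and their comparison with those for the orthogonal groups.

Section~\ref{sec setup} introduces the orbital integrals and the matching of orbits, and Section~\ref{sec statement} states the theorem. Section~\ref{sec prelim} contains preliminaries. Section~\ref{sec Lie} treats the Lie algebra models and the unit elements. The functional equations are proved in Sections~\ref{sec O} and~\ref{sec GL} and are compared in Section~\ref{sec compare}.

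\section{Notation, the groups and the orbital integrals}\label{sec setup}

\subsection{Notation}
Let $F$ be a nonarchimedean local field of characteristic zero and odd residual characteristic. We use the following notation:
\begin{itemize}
\item $\O$ is the ring of integers, $\varpi$ a uniformizer and $q=\#(\O/\varpi\O)$;
\item $\psi$ is an additive character of conductor $\O$;
\item $(\cdot,\cdot)$ is the quadratic Hilbert symbol, and $(\cdot,\cdot)_E$ is the product of the Hilbert symbols of the factors of an \'etale algebra $E$;
\item $F^n$ and $F_n$ are the spaces of columns and rows, and $e_1$ is the first basis column;
\item $|g|=|\det g|$ for a square matrix $g$, and $\Sc(\cdot)$ is the Schwartz--Bruhat space.
\end{itemize}
We identify algebraic groups with their $F$-points. A quadratic space is \emph{unramified} if it has a self-dual lattice $\Lambda$. The groups $\GL_n(\O)$, $\Or(\Lambda)$ and $\SO(\Lambda)$ have volume one.

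Let $M$ be the metaplectic double cover of $\SL_2$ and let $w\in M$ be the standard lift of $\sm01{-1}0$. In the Weil representation of $M$ attached to a quadratic form $Q$, the element $\sm1t01$ acts by $\psi(tQ)$. The element $w$ acts by a Weil index times the Fourier transform with kernel $\psi(Q(x+y)-Q(x)-Q(y))$.

\subsection{The double cover of $\GL_n$}
Let $\widetilde{\GL}_n$ be the double cover of \cite{BLS}, with its section $\s$. We write $\tilde C$ for a lift of $C$, and $n_+(y)=\sm1y01$, $n_-(x)=\sm10x1$ for block unipotent matrices. The following facts come from \cite{BLS,KP} and are collected in \cite[\S2.2]{MW1}.
\begin{enumerate}
\item[(C1)] Unipotent subgroups have canonical lifts, which are preserved by conjugation. We use them without comment. If $b,b'$ are upper unipotent then $\s(bCb')=b\,\s(C)\,b'$.
\item[(C2)] The two block embeddings lift to the covers, and their images commute up to the symbol of the two determinants. The product of the images is written $\tilde C_1\oplus\tilde C_2$.
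\item[(C3)] The formula $\tilde C^h=(\det C,\det h)\,\tilde h^{-1}\tilde C\tilde h$ defines a right action of $\GL_n$ by automorphisms, and $(\tilde C_1\oplus\tilde C_2)^{h_1\oplus h_2}=\tilde C_1^{h_1}\oplus\tilde C_2^{h_2}$. If $C$ has distinct eigenvalues, $E=F[C]$ and $h\in E^*$, then $\tilde C^h=(C,h)_E\,\tilde C$.
\item[(C4)] There is a splitting $\kappa$ over $\GL_n(\O)$, compatible with the block embeddings. It agrees with the canonical lifts, and with $\s$ on monomial matrices.
\end{enumerate}

A matrix is \emph{Hessenberg} if its subdiagonal entries are $1$ and the entries below them are $0$. Let $v$ be a cyclic vector for $Y\in\GL_n$ and put $h=(v,Yv,\dots,Y^{n-1}v)$. We say that $\tilde Y$ is \emph{normalized with respect to} $v$ if $\tilde Y^h=\s(h^{-1}Yh)$. This condition is invariant under the action of $\GL_n$ on pairs $(\tilde Y,v)$. By (C1), if $Y$ is Hessenberg then $\s(Y)$ is normalized with respect to $e_1$.

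\subsection{The exceptional representation}
Let $\theta_n$ be the exceptional representation of $\widetilde{\GL}_{2n}$ used in \cite[\S2.3]{MW1}. Put $m(C)=\diag(C,I)$ and $d(h)=\diag(h,h)$. Up to a scalar there is a unique nonzero functional $\ell$ on $\theta_n$ with $\ell(n_+(S)\xi)=\psi(\tr S)\ell(\xi)$ \cite[Theorem 3.1]{Kap}. We normalize it by $\ell(\xi^\circ)=1$, where $\xi^\circ$ is a fixed spherical vector. Set
\[
\xi[\tilde C]=|C|^{-(2n-1)/4}\,\ell(m(\tilde C)\xi).
\]
This vanishes for $C$ outside a bounded subset of $\Mat_n$. We have
\[
(\s(d(h))\xi)[\tilde C]=\beta(h)\,\xi[\tilde C^h],
\]
where $\beta(h)$ is a root of unity depending only on the square class of $\det h$. We write $\theta_n^-$ for the same representation equipped with the functional $\ell^-$ attached to $\psi^{-1}$. Then $\beta^-=\beta^{-1}$. For these facts see \cite{FK} and \cite[\S2.3]{MW1}. We also use the following.
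\begin{enumerate}
\item[(E1)] The Bernstein--Zelevinsky derivatives of $\theta_n$ of order at least $3$ vanish. The second derivative is $\theta_{n-1}$ twisted by a real power of $|\det|$ \cite[\S5]{Kab}.
\item[(E2)] For $\delta\in F^*$, the map sending $\xi\in\theta_1$ to $y\mapsto\xi[\s(\delta y^2)]$ is an $M$-map to the even part of the Weil representation of the form $\delta y^2$ \cite{GPS}.
\item[(E3)] The function $\xi^\circ[\cdot]$ is bi-invariant under $\kappa(\GL_n(\O))$. It is supported on the integral matrices whose elementary divisors all have even valuation. At $\s(\diag(\varpi^{2d_1},\dots,\varpi^{2d_n}))$, $d_1\ge\dots\ge d_n\ge0$, its value is $q^{\sum(i-1)d_i}$ \cite[Lemma 4.2]{FK}. It is the same for $\ell$ and $\ell^-$.
\end{enumerate}

\subsection{The orbital integrals for $\GL_{2n}$}\label{ss lin}
Let $G=\GL_{2n}$ and $K=\GL_{2n}(\O)$. The group $G$ acts on $\Sc(F_{2n})$ by $|g|^{1/2}\Phi(xg)$. A Fourier transform in the last $n$ coordinates transports this action to $\Sc(F^n\times F_n)$. There the subgroup $\SL_2\otimes I_n$ acts by the Weil representation of the form $(v,r)\mapsto rv$. Let $\phi^\circ$ be the characteristic function of $\O^n\times\O_n$. Put
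\[
\Pi=\theta_n\otimes\theta_n^-\otimes\Sc(F^n\times F_n).
\]
This is a representation of $G$. Each $\xi\in\Pi$ gives a function $\xi[\tilde A,\tilde B,v,r]$, and
\begin{equation}\label{eq action}
\begin{aligned}
(n_+(S)\xi)[\tilde A,\tilde B,v,r]&=\psi(\tr (A-B+vr)S)\,\xi[\tilde A,\tilde B,v,r],\\
(m(a)\xi)[\tilde A,\tilde B,v,r]&=|a|^n\,\xi[\tilde A\tilde a,\tilde B\tilde a,v,ra],\\
(d(h)\xi)[\tilde A,\tilde B,v,r]&=\xi[\tilde A^h,\tilde B^h,h^{-1}v,rh].
\end{aligned}
\end{equation}
The same formulas hold on $\theta_n\otimes\theta_n^-$, with $v,r$ omitted and $|a|^{n-1/2}$ in place of $|a|^n$.

A \emph{regular datum} is a tuple $z=(A,B,v,r)$ with $A,B\in\GL_n$ and $A-B+vr=I$, such that $v$ and $r$ are cyclic for $A$. Then $v$ is cyclic for $AB^{-1}$. Indeed, a nonzero row $x$ with $xv=0$ and $xA=\lambda xB$ would satisfy $x(A-B)=x$, and so would be an eigenvector of $A$. Likewise $rB^{-1}$ is cyclic for $AB^{-1}$. Choose lifts so that $\tilde A\tilde B^{-1}$ is normalized with respect to $v$, and define
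\[
J_z(\xi)=\int_{\GL_n}\xi[\tilde A^h,\tilde B^h,h^{-1}v,rh]\,dh.
\]
This is the linear orbital integral of \cite{MW1}, with the test function on $G$ absorbed into $\xi$. That integral is determined up to a sign, and the choice of lifts above is our way of fixing the sign. It plays the role of a transfer factor.

\subsection{The orthogonal orbital integrals and the matching of orbits}
Let $\R_N$ be the set of odd rational functions $R\in F(x)$ of degree $N$ that vanish at infinity. Consider triples $(W,X,u)$, where $W$ is a nondegenerate quadratic space of dimension $N$, $X\in\so(W)$, and $u$ is cyclic for $X$. The \emph{invariant}
\[
R(x)=\langle u,(x-X)^{-1}u\rangle
\]
gives a bijection from their isomorphism classes to $\R_N$. To recover the triple, take $W=F[x]/(p)$, where $p$ is the denominator of $R$, and let $\langle a,b\rangle$ be the sum of the finite residues of $a(-x)b(x)R(x)$.

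For $N=2n$, consider also triples $(Y,v,r)$ with $Y\in\GL_n$ and $v,r$ cyclic. Their $\GL_n$-orbits are in bijection with $\R_{2n}$ through the invariant
\[
R(x)=x\,r(x^2-Y)^{-1}v.
\]
If the invariants agree then $\det(x-X)=\det(x^2-Y)$. In particular the square class of $\det Y$ is the discriminant of $W$.

Now let $\dim W=2n$ and $V=W\oplus Fe$, with $\langle e,e\rangle=-1$. A pair $(X,u)\in\so(W)\times W$ defines $\X\in\so(V)$ by $\X e=u$ and $\X y=Xy+\langle u,y\rangle e$ for $y\in W$. Write
\[
c(X,u)=(1-\X)(1+\X)^{-1}\in\SO(V),\qquad c(X)=(1-X)(1+X)^{-1}\in\SO(W).
\]
For a regular datum $z$, let $R_z$ be the invariant of $(AB^{-1},v,rB^{-1})$ and let $(W_z,X,u)$ be the corresponding triple. Then
\begin{equation}\label{eq charpoly}
\det(x-\X)=x\det(x^2-I-B^{-1}).
\end{equation}
Hence $g_z=c(X,u)$ is defined, and $|1+g_z|=|B|$. The $R_z$ form a dense open subset of $\R_{2n}$. The map $z\mapsto(W_z,g_z)$ is the matching of regular orbits in our coordinates.

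Let $f$ be a family of functions in $\Sc(\SO(V))$, one for each isometry class of $W$. Define
\[
I_z(f)=\int_{\Or(W_z)}f(h^{-1}g_zh)\,dh.
\]
We say that $\xi$ \emph{matches} $f$ if $J_z(\xi)=I_z(f)$ for all regular $z$. The groups act freely and properly on the regular sets. Thus all the orbital integrals in this paper converge and are locally constant, and it is enough to compare them on a dense set.

We record one symmetry. Let $\jmath=\diag(-1_W,1)$ and $z^*=(-B,-A,v,r)$. A direct computation gives $\jmath\,c(X,u)=c(X^{-1},-X^{-1}u)$. The invariant of $(X^{-1},-X^{-1}u)$ is that of $(BA^{-1},v,-rA^{-1})$. Therefore
\begin{equation}\label{eq sym}
W_{z^*}=W_z,\quad\text{and $g_{z^*}$ is conjugate to $g_z\jmath$ under $\Or(W_z)$.}
\end{equation}

\section{The Fundamental Lemma for the spherical Hecke algebras}\label{sec statement}

Let $\H$ be the spherical Hecke algebra of $G$. The Satake transform identifies it with the symmetric Laurent polynomials in $t_1,\dots,t_{2n}$. Suppose that $W$ has a self-dual lattice $\Lambda$. Put $K_W=\SO(\Lambda)$ and $K_V=\SO(\Lambda\oplus\O e)$, and let $\H_W$ and $\H_V$ be the corresponding Hecke algebras. There are homomorphisms
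\[
b_V:\H\to\H_V,\qquad b_W:\H\to\H_W.
\]
They restrict Satake transforms to the parameters $(a_1^{\pm1},\dots,a_n^{\pm1})$, except that for nonsplit $W$ the map $b_W$ restricts to $(a_1^{\pm1},\dots,a_{n-1}^{\pm1},1,-1)$. For $f_W\in\H_W$ and $f\in\Sc(\SO(V))$ put $(f_W*f)(g)=\int_{\SO(W)} f_W(h)f(h^{-1}g)\,dh$. For $f_1,f_2\in\H$ put
\[
\xi(f_1,f_2)=\Pi(f_1)\Big(\big((\theta_n\otimes\theta_n^-)(f_2)(\xi^\circ\otimes\xi^\circ)\big)\otimes\phi^\circ\Big).
\]

\begin{theorem}\label{thm main}
Let $f_1,f_2\in\H$, let $z$ be a regular datum, and let $W=W_z$.
\begin{enumerate}
\item If $W$ is unramified, then $J_z(\xi(f_1,f_2))=I_z(b_W(f_2)*b_V(f_1))$.
\item Otherwise $J_z(\xi(f_1,f_2))=0$.
\end{enumerate}
\end{theorem}

Our lifts differ from $\s(A),\s(B)$ by values of the cocycle and by Hilbert symbols. For a datum over a number field the product of these signs over all places is therefore $1$, as a global comparison requires. From now on, spherical functions are understood to be zero on the spaces $W$ that are not unramified. With this convention the theorem says that $\xi(f_1,f_2)$ matches $b_W(f_2)*b_V(f_1)$.

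\section{Preliminaries}\label{sec prelim}

\subsection{Signs}
We will not need the exact values of the metaplectic signs, only the quantities on which they depend.

\begin{lemma}\label{lem signs}
Let $Y,A,B$ be invertible Hessenberg matrices, with $A-B-I$ zero below the first row. Let $a\in F^*$ and let $y$ be a row. Each lift below is normalized with respect to $e_1$ up to a sign. The sign depends only on the square classes of the listed parameters, and it is $1$ if their valuations are even.
\begin{enumerate}
\item $\s(Y)^{-1}$, with parameter $\det Y$.
\item $\s(A)\s(B)^{-1}$, with parameters $\det A$ and $\det B$.
\item $n_-(a^{-1}e_1)(\s(a)\oplus\s(Y))n_+(y)$ and $n_+(y)(\s(a)\oplus\s(Y))n_-(Y^{-1}e_1)$, with parameters $a$ and $\det Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The determinant of a Hessenberg matrix is, up to sign, its upper right entry plus a polynomial in the other entries. So in each case the data form a variety $\mathbb G_m^k\times\mathbb A^l$, with the listed parameters as coordinates on $\mathbb G_m^k$. The vector $e_1$ is cyclic at every point, over any field.

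The cover is the push-out by the Hilbert symbol of an extension of $\GL_n$ by the Zariski sheaf $\mathbf K_2$ \cite{BD}. Hessenberg matrices lie in a single Bruhat cell. Hence both the displayed lift and the normalized lift come from sections of this extension over $\mathbb G_m^k\times\mathbb A^l$. Their ratio lies in $H^0(\mathbb G_m^k\times\mathbb A^l,\mathbf K_2)$. By homotopy invariance and the computation for a torus \cite[\S3]{BD}, this group is generated by symbols in constants and in the coordinates of $\mathbb G_m^k$. This proves the first assertion.

For the second we may take the parameters to be units and the other coordinates integral. Then both lifts are given by $\kappa$.
\end{proof}

\subsection{Fourier--Jacobi modules}
The group $M$ acts on $\theta_n$ through the unique lift of the embedding $\SL_2\otimes I_n\subset\GL_{2n}$. If $n=n_1+n_2$, this action is the product of two commuting actions, through $\SL_2\otimes I_{n_1}$ and $\SL_2\otimes I_{n_2}$. We call these the actions on the first and second block. Since $M$ is perfect, each action commutes with any lift of a matrix that centralizes the corresponding $\SL_2$.

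\begin{lemma}\label{lem FJ}
Fix $\tilde Y_1\in\widetilde{\GL}_{n_1}$. There is a linear map
\[
\theta_n\to\Sc(\Mat_{n_2\times n_1}\times\Mat_{n_1\times n_2})\otimes\theta_{n_2},\qquad\xi\mapsto\xi',
\]
such that
\[
\xi[n_-(x)(\tilde Y_1\oplus\tilde Y_2)n_+(y)]=\pm\,\xi'(x,y)[\tilde Y_2],
\]
where the sign depends only on the square class of $\det Y_2$. The map intertwines the action of $M$ on the second block with the tensor product of the Weil representation of $\tr(xY_1y)$ and $\theta_{n_2}$. The same holds with the two blocks interchanged.
\end{lemma}

\begin{proof}
Translating $\xi$ by $m(\tilde Y_1\oplus1)$, we may assume that $\tilde Y_1=1$.

Suppose first that $n_1=1$. Let $Z$ be the root group in position $(1,n+1)$. Let $H$ be the Heisenberg group generated by $Z$ and the root groups $(1,i)$ and $(i,n+1)$ with $i\ne1,n+1$. It is normalized by $G'=\GL_{2n-2}$, embedded in the remaining coordinates. By the Stone--von Neumann theorem,
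\[
(\theta_n)_{Z,\psi}\simeq\Sc(F^{n-1}\times F_{n-1})\otimes\theta'.
\]
Here $H$ acts only on the first factor, $G'$ acts on that factor as in \S\ref{ss lin}, and $\theta'$ is a representation of $\widetilde{G'}$. Take coinvariants for the root groups $(i,n+1)$. By (E1), the result is the second derivative of $\theta_n$ up to a twist, so $\theta'\simeq\theta_{n-1}\otimes|\det|^\mu$ for some real $\mu$.

By its equivariance, $\ell$ factors through $(\theta_n)_{Z,\psi}$ as evaluation at $(0,0)$ tensored with the functional $\ell$ of $\theta_{n-1}$. Since $\beta$ is unitary, $\mu=0$. Now $m(n_+(y))$ and $\diag(I,n_-(x))^{-1}$ lie in $H$ and act on the first factor by translations. Also $m(1\oplus Y_2)$ multiplies evaluation at $(0,0)$ by $|Y_2|^{1/2}$, which is the ratio of the normalizing factors for $\theta_n$ and $\theta_{n-1}$. This gives the formula, with a map that is equivariant for all of $\widetilde{\SL}_{2n-2}$.

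For general $n_1$, repeat this $n_1$ times, each time setting to zero the variables that belong to the first block. To interchange the blocks, apply $d(h)$ with $h$ a permutation matrix.
\end{proof}

\subsection{A comparison in rank one}\label{ss rankone}
Let $\T$ and $\T'$ be $M$-modules, each with a linear map to the functions on the same set. Two vectors \emph{match} if they have the same image. We call $\T$ and $\T'$ \emph{compatible} if the space of matching pairs is $M$-stable. In that case the quotient of $\T\oplus\T'$ by the matching pairs is an $M$-module of functions, to which both $\T$ and $\T'$ map equivariantly. Conversely, the existence of such a module implies compatibility. It follows that compatibility is preserved by tensor products.

Let $E$ be an \'etale $F$-algebra, $E'$ a quadratic \'etale $E$-algebra with norm $\mathrm N$, and $\eta$ the associated character of $E^*$. Let $\epsilon$ run through representatives of $E^*/\mathrm NE'^*$.

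\begin{lemma}\label{lem rankone}
Let $M$ act on $\Sc(E\times E)$ and on $\bigoplus_\epsilon\Sc(E')$ by the Weil representations of the forms $\Tr_{E/F}(vr)$ and $\Tr_{E/F}(\epsilon\,\mathrm Nu)$. Attach to $\phi$ and $(f_\epsilon)$ the functions on $E^*$ given by
\[
J(c)=\int_{E^*}\phi(t^{-1},ct)\eta(t)\,d^*t,\qquad I(\epsilon\,\mathrm Nu)=\int_{\mathrm Nt=1}f_\epsilon(tu)\,dt.
\]
Then the two modules are compatible.
\end{lemma}

\begin{proof}
This is well known; compare \cite{Z,BP}. We may assume that $E$ is a field. Upper unipotent elements multiply both functions by the same character, so it remains to treat $w$.

Let $\chi$ be a quasicharacter of $E^*$ with real part in $(0,1)$, and denote Mellin transforms by $J(\chi)$ and $I(\chi)$. These are Tate integrals of $\phi$ and of the $f_\epsilon$. Tate's functional equation shows that $w$ replaces $J(\chi^{-1}|\cdot|)$ by $\gamma(\chi)\gamma(\chi\eta)J(\chi\eta)$. The Weil index of $\epsilon\mathrm N$ is $\lambda\eta(\epsilon)$, where $\lambda$ is the Langlands constant of $E'/E$. Hence $w$ replaces $I(\chi^{-1}|\cdot|)$ by $\lambda\gamma(\chi\circ\mathrm N)I(\chi\eta)$. The two factors are equal by \cite[\S1 and Theorem 4.7]{JL}.
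\end{proof}

\section{Fourier transforms and the unit elements}\label{sec Lie}

\subsection{The Lie algebra models}
For $N\ge0$ let $\Sc_N=\bigoplus_W\Sc(\so(W)\times W)$, summed over the isometry classes of spaces of dimension $N$. If $(W,X,u)$ has invariant $R$, put
\[
I_R(f)=\int_{\Or(W)}f(h^{-1}Xh,h^{-1}u)\,dh.
\]
There are two commuting actions of $M$ on $\Sc_N$: the Weil representation $\omega_1$ of $\langle u,u\rangle$, and the Weil representation $\omega_2$ of $\frac12\tr X^2$.

On the linear side we define modules $\T_N$, also with two actions.
\begin{itemize}
\item For $N=2n$ let $\T_N=\theta_n\otimes\Sc(F^n\times F_n)$. The action $\omega_1$ is the Weil representation of $rv$, and $\omega_2$ is the action on $\theta_n$. If $(Y,v,r)$ has invariant $R$ and $\tilde Y$ is normalized with respect to $v$, put
\[
J_R(\xi)=\int_{\GL_n}\xi[\tilde Y^h,h^{-1}v,rh]\,dh.
\]
\item For $N=2n-1$ let $\T_N=\theta_n$. The actions $\omega_1$ and $\omega_2$ are those on the first and second block of $n=1+(n-1)$. Consider invertible matrices $Y=\sm arv{Y'}$ with $v,r$ cyclic for $Y'$. Their $\GL_{n-1}$-orbits are in bijection with $\R_N$ through
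\[
R(x)=x^{-1}\big(a+r(x^2-Y')^{-1}v\big).
\]
With $\tilde Y$ normalized with respect to $e_1$, put $J_R(\xi)=\int_{\GL_{n-1}}\xi[\tilde Y^{1\oplus h}]\,dh$.
\end{itemize}

We write $\xi\sim f$ if $J_R(\xi)=I_R(f)$ for all $R\in\R_N$. We call a factor \emph{harmless} if it is a nonzero number that depends only on the isometry class of $W$. Such a factor can be absorbed into $f$, and doing so commutes with $\omega_1$ and $\omega_2$.

\subsection{Compatibility with the two actions}

\begin{proposition}\label{prop compat}
If $\xi\sim f$, then $\omega_i(g)\xi\sim\omega_i(g)f$ for $i=1,2$ and all $g\in M$.
\end{proposition}

Since $\psi$ may be replaced by $\psi^{-1}$, the same holds for $\theta_n^-$.

\begin{proof}
We repeatedly use the following reduction. Suppose that the integrand of an orbital integral over $H$ is supported in a fixed set that is compact modulo a closed unimodular subgroup $H_0$. Choose $\alpha\in\Sc(H)$ with $\int_{H_0}\alpha(h_0h)\,dh_0=1$ on this set. Then the integral equals the $H_0$-orbital integral of the average of the test vector against $\alpha$. Averaging commutes with $\omega_1$ and $\omega_2$, and one $\alpha$ serves for finitely many vectors.

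\emph{The action $\omega_1$ for $N=2n$.} Fix an invertible Hessenberg matrix $Y$ with distinct eigenvalues. Let $E=F[Y]$ and $E'=E[\sqrt Y]$. The $R\in\R_N$ with denominator $\det(x^2-Y)$ are the functions $x\Tr_{E/F}(c/(x^2-Y))$ with $c\in E^*$.

Identify $F^n=Ee_1$ with $E$, and $F_n$ with $E$ by the trace form. Reduce to the centralizer $E^*$ of $Y$ and evaluate at $\s(Y)$. By (C3), $J_R$ becomes the integral $J(c)$ of Lemma~\ref{lem rankone}.

If $c=\epsilon\,\mathrm Nu$, the orthogonal triple is $(E',\sqrt Y,u)$ with the form $\Tr_{E/F}(\epsilon\mathrm N)$. The centralizer of $\sqrt Y$ is the group of norm one elements, so $I_R$ becomes $I(c)$. Lemma~\ref{lem rankone} gives the assertion for these $R$, and they are dense as $Y$ varies.

\emph{The action $\omega_1$ for $N=2n-1$.} Fix $Y'$ of size $n-1$ as above and let $E=F[Y']$. Write
\[
Y=n_+(y)(a_0\oplus Y')n_-(Y'^{-1}v),\quad\text{so that}\quad R(x)=\frac{a_0}x+x\,y(x^2-Y')^{-1}v.
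\]
These $R$ are parametrized by $(a_0,c)\in F^*\times E^*$, where $c$ is attached to $(Y',v,y)$. Reduce to $E^*$ and apply Lemma~\ref{lem FJ} with $Y'$ as the fixed block. This produces a vector in $\theta_1\otimes\Sc(E\times E)$. By Lemma~\ref{lem signs}(3), $J_R$ is obtained by evaluating the first factor at $\s(a_0)$ and applying $J(c)$ to the second, up to a sign depending on the square class of $a_0$.

If $a_0=\delta u_0^2$ and $c=\epsilon\,\mathrm Nu_1$, the orthogonal triple is
\[
(\langle\delta\rangle\oplus E',\ 0\oplus\sqrt{Y'},\ (u_0,u_1)).
\]
Reducing to the centralizer gives, for each $(\delta,\epsilon)$, a function in $\Sc(F)\otimes\Sc(E')$ that is even in the first variable. We absorb the signs into these functions. The assertion now follows from (E2), Lemma~\ref{lem rankone} and the remark on tensor products in \S\ref{ss rankone}.

\emph{The action $\omega_2$.} We use induction on $N$; the action is trivial for $N\le1$. Fix $b\in F^*$ and consider $R=b/(x-R')$ with $R'\in\R_{N-1}$. These $R$ are dense as $b$ varies. We construct $f'\in\Sc_{N-1}$ and $\xi'\in\T_{N-1}$ with
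\[
I_R(f)=I_{R'}(f'),\qquad J_R(\xi)=\pm J_{R'}(\xi'),
\]
where the sign is harmless, by maps that carry $\omega_2(g)$ to $\omega_1(g)\omega_2(g)$. This suffices.

On the orthogonal side $\langle u,u\rangle=b$. Let $W'=u^\perp$, with the form multiplied by $-1/b$. Let $X'$ be the compression of $X$ to $W'$ and let $u'=Xu$. Then $(W',X',u')$ has invariant $R'$, and
\[
\tfrac12\tr X^2=\tfrac12\tr X'^2+\langle u',u'\rangle_{W'}.
\]
Reducing to the stabilizer $\Or(W')$ of $u$ gives $f'$.

If $N=2n$, take $v=e_1$ and $r=b\,{}^te_1$. Then $Y$ has invariant $R'$ in the odd model. Reducing to the stabilizer $\GL_{n-1}$ of $(v,r)$ gives $\xi'$.

If $N=2n-1$, then $a=b$ and we may write
\begin{equation}\label{eq odd descent}
Y=n_-(b^{-1}v)(b\oplus Y'')n_+(y).
\end{equation}
The triple $(Y'',v,y)$ has invariant $R'$. Lemma~\ref{lem FJ}, with $b$ as the fixed block, gives $\xi'$. The sign is harmless by Lemma~\ref{lem signs}(3).
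\end{proof}

\subsection{The unit elements}
Let $\xi_N^\circ\in\T_N$ be $\xi^\circ\otimes\phi^\circ$ or $\xi^\circ$, according to the parity of $N$. Let $f_N^\circ\in\Sc_N$ be the characteristic function of $\so(\Lambda)\times\Lambda$ on each unramified space. Then $I_R(f_N^\circ)$ is the number of self-dual lattices that contain $u$ and are stable under $X$.

\begin{lemma}\label{lem Lie unit}
We have $\xi^\circ_N\sim f^\circ_N$.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Let $\Delta(R)=J_R(\xi_N^\circ)-I_R(f_N^\circ)$ and $b=\lim_{x\to\infty}xR(x)$. If $b\notin\O$, both terms vanish.

If $b\in\O^*$, the descent in the last proof gives $\Delta(R)=\Delta(R')=0$. Indeed, a self-dual lattice containing $u$ splits off $\O u$, and for even $N$ a lattice with $v,r$ integral splits off $\O v$. For odd $N$ apply (E3) and Lemma~\ref{lem signs}(3) to \eqref{eq odd descent}.

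By Proposition~\ref{prop compat} for $\omega_1$, the function $\Delta$ lies in an $M$-module in which $\sm1t01$ acts by $\psi(tb)$. It is therefore fixed by $\sm1t01$ for $t\in\varpi^{-1}\O$. It is also fixed by $\sm10t1$ for $t\in\O$, because both unit vectors are. These elements generate $M$. So $\Delta$ is fixed by all $\sm1t01$, and it vanishes on the dense set $b\ne0$.
\end{proof}

\begin{proposition}\label{prop unit}
The vector $\xi^\circ\otimes\xi^\circ\otimes\phi^\circ$ matches the characteristic function of $K_V$.
\end{proposition}

\begin{proof}
Here $I_z$ counts the self-dual lattices of $V$ that contain $e$ and are stable under $g=g_z$. By \eqref{eq charpoly}, the eigenvalues of $g$ are $1$ and pairs $\zeta^{\pm1}$, and those of $B$ are the numbers $-(1+\zeta)^2/4\zeta$. Both sides vanish unless the eigenvalues of $B$ are integral, so we assume that they are.

Decompose $B=B_1\oplus B_2$, where the eigenvalues of $B_1$ are units and those of $B_2$ are not. Decompose $v$, $r$ and $D=B+I$ accordingly. Put
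\[
Y_1=\begin{pmatrix}1-r_2D_2^{-1}v_2&r_1B_1^{-1}\\v_1&D_1B_1^{-1}\end{pmatrix},\qquad Y_2=B_2D_2^{-1}.
\]
Let $R_1$ be the invariant of $Y_1$ in the odd model, and let $R_2$ be the invariant of $(Y_2,v_2,r_2D_2^{-1})$. We show that
\[
I_z=I_{R_1}(f^\circ)I_{R_2}(f^\circ),\qquad J_z=J_{R_1}(\xi^\circ)J_{R_2}(\xi^\circ).
\]
The proposition then follows from Lemma~\ref{lem Lie unit}.

Multiply the form on $V$ by $-1$. The invariant of $(V,\X,e)$ is then
\[
\frac1{x-R_z(x)}=\frac{1+r(x^2B-D)^{-1}v}{x}=R_1(x)+x\,r_2D_2^{-1}(x^2-Y_2^{-1})^{-1}v_2.
\]
This corresponds to the decomposition $V=V_1\oplus V_2$ in which $V_2$ carries the eigenvalues of $g$ congruent to $-1$. By Hensel's Lemma every $g$-stable lattice decomposes along $V_1\oplus V_2$. On $V_1$ we have $\O[g]=\O[\X]$, and on $V_2$ we have $\O[g]=\O[\X^{-1}]$. With the two components of $e$, these operators have invariants $R_1$ and $R_2$. This gives the first factorization.

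The integral $J_z$ is a sum over the lattices on which $B,v,r$ are integral. These lattices decompose along $B_1\oplus B_2$, and $B_1$ and $D_2$ are invertible on the summands. The integrands for $R_1$ and $R_2$ are together supported on the same lattices.

Now $B=B_1\oplus Y_2D_2$. Moreover $1\oplus A$ is transformed first into $\sm1rvD$ and then into $Y_1(1\oplus B_1)\oplus D_2$ by left and right multiplication by unipotent matrices. Their blocks are, up to sign, $v$, $r$, $D_2^{-1}v_2$ and $r_2D_2^{-1}$, so they are integral on every such lattice. Lift these identities to the cover once and for all, and apply (C3) and (E3). For each of these lattices, given by $h=h_1\oplus h_2$, we get
\[
\xi^\circ[\tilde A^h]\,\xi^\circ[\tilde B^h]=\pm\,\xi^\circ[\tilde Y_1^{1\oplus h_1}]\,\xi^\circ[\tilde Y_2^{h_2}]\,\xi^\circ[\tilde B_1^{h_1}]^2\,\xi^\circ[\tilde D_2^{h_2}]^2.
\]
The sign is independent of $h$, and the two squares equal $1$.

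To find the sign we may assume that some term is nonzero. Then $\det A$ and $\det B$ have even valuation, and $\O[B]v$ is one of the lattices. By (C1) and (E3), $\xi^\circ[\s(Y)]=1$ for every integral Hessenberg matrix $Y$ whose determinant has even valuation. So at the lattice $\O[B]v$ the factors for $Y_1$ and $Y_2$ equal $1$. By Lemma~\ref{lem signs}(2) the left side also equals $1$. Hence the sign is $+$.
\end{proof}

\section{Functional equations on the orthogonal groups}\label{sec O}

Let $L(s)\in\H[[q^{-s}]]$ be $|g|^{s+n}$ times the characteristic function of $\Mat_{2n}(\O)$. Let $L^\vee(s)$ be its image under $g\mapsto g^{-1}$. Their Satake transforms are $\prod_i(1-t_i^{\pm1}q^{-s-1/2})^{-1}$. Write $L_W(s)$ and $L_V(s)$ for their common images under $b_W$ and $b_V$. In this section $W$ is unramified of dimension $2n$.

\subsection{Doubling sections}
Let $U$ be $W$ or $V$, with self-dual lattice $\Lambda$, and put $\rho=(\dim U-1)/2$. Let $U^\square=U\oplus U^-$, where $U^-$ carries the negative of the form. Let $\Ps_U(s)$ be the degenerate principal series of $\Or(U^\square)$. We realize it as the smooth functions of a Lagrangian and a nonzero element of its top exterior power, homogeneous of degree $-s-\rho$ in the latter.

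For $X\in\so(U)$ let $\Phi(X)$ be the value at $\Gamma(X)=\{(p+Xp,p-Xp):p\in U\}$, with the element given by a basis of $\Lambda$. The spherical section satisfies
\[
\Phi_s^\circ(X)=[\Lambda+X\Lambda:\Lambda]^{-s-\rho}=|1+g|^{s+\rho}\,[\Lambda+g\Lambda:\Lambda]^{-s-\rho},
\]
where $g$ is the Cayley transform of $X$. The unramified computation of the doubling method (\cite{PSR}, \cite[Proposition 3]{LR}) states that
\begin{equation}\label{eq PSR}
L_U(s)(g)=d_U(s)\,[\Lambda+g\Lambda:\Lambda]^{-s-\rho},\qquad d_U(s)=\prod_{i=0}^{n-1}(1-q^{2i-2s-2\rho})^{-1}.
\end{equation}

A \emph{Hecke section} is a finite sum $\Phi_s=d_U(s)\sum c_i\,g_i\Phi_s^\circ$, where $c_i\in\mathbb C$ and $g_i\in\Or(U^\square)$ do not depend on $s$. Its restriction to $\so(U)$ is a Laurent series in $q^{-s}$ with coefficients in $\Sc(\so(U))$. The series converges in $L^1$ for large $\Re s$.

\subsection{The functional equations}
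Let $\Ft_2$ and $\Ft_1$ be the Fourier transforms on $\so(W)$ and on $W$, with kernels $\psi(\tr XZ)$ and $\psi(2\langle u,u'\rangle)$. They agree with $\omega_2(w)$ and $\omega_1(w)$ up to harmless factors. We identify $\so(V)$ with $\so(W)\times W$ as before.

\begin{proposition}\label{prop O}
Let $Z\in\so(W)$ be invertible and let $\Phi_s$ be a Hecke section.
\begin{enumerate}
\item If $U=W$, then $\Ft_2\Phi_{-s}(Z)=|Z|^{-s}\,\Ft_2\Phi_s(Z)$.
\item Let $U=V$, and let $\tau\in\Or(V^\square)$ be the reflection in $e$ in the first summand. Suppose that $\Phi_s$ is fixed by $\tau$. Then, for a fixed choice of sign,
\[
\Ft_1\Ft_2\Phi_{-s}(Z,\pm Zu)=|Z|^{-s-1/2}\,\Ft_2\Phi_s(Z,u).
\]
\end{enumerate}
In each case both sides are Laurent polynomials in $q^{-s}$, so the identity holds coefficient by coefficient.
\end{proposition}

\begin{proof}
The standard intertwining operator $\mathcal M_U:\Ps_U(s)\to\Ps_U(-s)$ has as its kernel the $(s-\rho)$-th power of the absolute value of the pairing between top exterior powers. On a Hecke section it gives $\mathcal M_U\Phi_s=a(s)\Phi_{-s}$, where $a$ is a nonzero rational function independent of the section.

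For $U=W$ we use the results of Karel \cite{Kar}; see also \cite[\S5]{LR}. The functional $\Phi\mapsto\Ft_2\Phi(Z)$ continues to all $s$, and it sends sections that are polynomial in $q^{\pm s}$ to Laurent polynomials. It satisfies
\begin{equation}\label{eq Karel}
\Ft_2(\mathcal M_W\Phi)(Z)=a'(s)\,|Z|^{-s}\,\Ft_2\Phi(Z),\qquad\Phi\in\Ps_W(s),
\end{equation}
with $a'$ independent of $Z$ and $\Phi$. This proves (1) up to a factor that depends only on $s$.

To find the factor, take $\Phi_s=d_W(s)\Phi_s^\circ$ and $Z$ unimodular. If $k=s+\rho$ is a large integer, then $\Ft_2\Phi_s^\circ(Z)$ is the density of representations of a unimodular alternating form of rank $2n$ by one of rank $2k$. Hence
\begin{equation}\label{eq density}
\Ft_2\Phi^\circ_s(Z)=\prod_{i=0}^{n-1}(1-q^{2i-2k})=d_W(s)^{-1}.
\end{equation}
So the factor is $1$.

For (2), write $u'\wedge u$ for the map $y\mapsto\langle u,y\rangle u'-\langle u',y\rangle u$. Eliminating the two $e$-coordinates shows that the pairing of $\Gamma(X',u')$ with $\tau\Gamma(X,u)$ is a unit times $\det(X'-X\pm u'\wedge u)$. Therefore
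\[
(\tau\mathcal M_V\Phi)(X,u)=(\mathcal M_W\mathcal N_u\Phi)(X),\qquad\mathcal N_u\Phi(X)=\int_W\Phi(X\mp u'\wedge u,u')\,du'.
\]
We check that $\mathcal N_u$ maps $\Ps_V(s)$ to $\Ps_W(s-\frac12)$. The unipotent radical of the stabilizer of the line through $(e,-e)$ is a copy of $W^\square$. The value of $\mathcal N_0\Phi$ at a Lagrangian $\Gamma$ of $W^\square$ is an integral over the quotient $W^\square/\Gamma$ of this radical. This description is equivariant for $\Or(W^\square)$ and gives the required degree of homogeneity. Finally $\mathcal N_u$ is $\mathcal N_0$ composed with translation by a unipotent element of the Levi subgroup $\GL(V)$. For large $u'$ the integrand is homogeneous of degree $-2s-2n$, so the poles of $\mathcal N_u$ lie on $\Re s=0$.

Now apply \eqref{eq Karel} at $s-\frac12$ and use $\tr Z(u'\wedge u)=-2\langle Zu,u'\rangle$. After replacing $s$ by $-s$, this proves (2) up to a factor that depends only on $s$.

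Again take the spherical section, with $Z$ unimodular and $u=0$. Then $\Phi_s^\circ(\cdot,0)$ is the spherical section of $\Ps_W(s+\frac12)$. Also $\mathcal N_0\Phi_s^\circ$ is $(1-q^{-2s-2n})/(1-q^{-2s})$ times the spherical section of $\Ps_W(s-\frac12)$. By \eqref{eq density},
\[
\Ft_2\Phi_s^\circ(Z,0)=\Ft_1\Ft_2\Phi_s^\circ(Z,0)=d_V(s)^{-1}.
\]
So this factor is $1$ as well.

In both identities the poles of the right side lie in $\Re s<0$, and those of the left side lie in $\Re s\ge0$. Hence there are no poles.
\end{proof}

Changing the sign of $Z$ or of $u$ does not change the invariant of $(W,Z,u)$. So these signs, and the choice between $\psi$ and $\psi^{-1}$ in $\Ft_2$, have no effect on orbital integrals.

\subsection{The sections attached to test functions}\label{ss sections}
\subsubsection{The group $\SO(V)$}
Let $f\in\Sc(\SO(V))$ be right $K_V$-invariant. By \eqref{eq PSR},
\[
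\Phi_s^V[f](X,u)=|1+g|^{s+n}(f*L_V(s))(g),\qquad g=c(X,u),
\]
is the restriction of a Hecke section. It involves only translates by elements acting on the second summand of $V^\square$, so it is fixed by $\tau$. Since $\jmath\in K_V$, we deduce from \eqref{eq sym} that
\begin{equation}\label{eq OV}
\begin{aligned}
I_{R_z}(\Phi^V_{-s}[f])&=|B|^{n-s}\,I_z(f*L_V(-s)),\\
I_{R_{z^*}}(\Phi^V_s[f])&=|A|^{n+s}\,I_z(f*L_V(s)).
\end{aligned}
\end{equation}

\subsubsection{The group $\SO(W)$}
Here we use different coordinates. Comparing graphs shows that
\[
c(X,u)=c(X)\,c(0,\bar u),\qquad\bar u=(1-X)^{-1}u,
\]
whenever both sides are defined. Let $z$ be a regular datum for which $C=I-vr$ is invertible, and put $\bar r=-rC^{-1}$. Then $(W_z,X,\bar u)$ has the same invariant as $(AB^{-1},v,\bar r)$. We denote it by $\bar R_z$. The $\bar R_z$ are dense in $\R_{2n}$, and $\langle\bar u,\bar u\rangle=\bar rv$.

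Let $f=f_W*1_{K_V}$ with $f_W\in\H_W$, and fix $\alpha\in\Sc(F\setminus\{1\})$. With $\rho=n-\frac12$, put
\[
\Phi^W_s[f](X,\bar u)=\alpha(\langle\bar u,\bar u\rangle)\,|1+c(X)|^{s+\rho}\,(L_W(s)*f)(c(X)c(0,\bar u)).
\]
For fixed $\bar u$ this is a Hecke section for $W$, because $h\mapsto f(h\,c(0,\bar u))$ is a left $K_W$-invariant function of compact support on $\SO(W)$. It is locally constant in $\bar u$. It also has compact support in $\bar u$, because
\[
c(0,\bar u)^{-1}e=\frac{2(e+\bar u)}{1-\langle\bar u,\bar u\rangle}-e
\]
is integral on the support. Thus its coefficients lie in $\Sc_{2n}$. As above,
\begin{equation}\label{eq OW}
\begin{aligned}
I_{\bar R_z}(\Phi^W_{-s}[f])&=\alpha(\bar rv)\,|BC^{-1}|^{\rho-s}\,I_z(L_W(-s)*f),\\
I_{\bar R_{z^*}}(\Phi^W_s[f])&=\alpha(\bar rv)\,|AC^{-1}|^{\rho+s}\,I_z(L_W(s)*f).
\end{aligned}
\end{equation}

\section{Functional equations on $\GL_{2n}$}\label{sec GL}

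\subsection{An expansion of the Hecke action}
We also write $w$ for the image $\sm0I{-I}0$ of $w$ in $G$. Fix $C\in\GL_n$. For $g\in G$, let $g_1,g_2$ be the top and bottom $n$ rows of $g$, and let $y_1,y_2$ be the left and right $n$ columns of $g^{-1}$. Put
\[
\Psi_C(g)=\begin{cases}|C|^{n-s}|g|^s&\text{if $g_2$ and $y_2C$ are integral,}\\0&\text{otherwise.}\end{cases}
\]
Then $\Psi_C(m(a)g)=|a|^s\Psi_C(g)$. The map $g\mapsto(g_2,y_2)$ identifies $m(\GL_n)\backslash G$ with the closed set $g_2y_2=I$. So $\Psi_C$ has compact support modulo $m(\GL_n)$. The next lemma is a form of the relation between Godement--Jacquet integrals and Shalika integrals in \cite{FJ}.

\begin{lemma}\label{lem GJ}
Let $\xi$ be a $K$-fixed vector in a smooth representation of $G$. Let $\lambda$ be a linear form with $\lambda\circ n_+(S)=\psi(\tr S)\lambda$. Then, as Laurent series in $q^{-s}$ and in $q^s$ respectively,
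\begin{align*}
\lambda(m(C)L(s)\xi)&=\int_G\Psi_C(g)\lambda(g\xi)\,dg,\\
\lambda(m(C)L^\vee(-s)\xi)&=\int_G\Psi_C(wg)\lambda(g\xi)\,dg.
\end{align*}
\end{lemma}

\begin{proof}
For a smooth vector $\xi'$, both $\lambda(m(a)\xi')$ and $\lambda(\diag(I,a^{-1})\xi')$ vanish for $a$ outside a bounded set. So each coefficient on the right is an integral over a compact set.

Let $\varphi\in\Sc(\Mat_{n\times2n})$ and $\hat\varphi(y)=\int\varphi(x)\psi(\tr xy)\,dx$. Partial Fourier inversion, applied to $x\mapsto\varphi(xg)$, gives
\[
\int\varphi(g_1+Sg_2)\psi(\tr S)\,dS=|g|^{-n}\int\hat\varphi(y_2-y_1S)\psi(\tr S)\,dS.
\]
Left multiplication by $n_+(S)$ fixes $g_2$ and $y_1$, and it replaces $g_1$ and $y_2$ by $g_1+Sg_2$ and $y_2-y_1S$. Hence, in an integral against $\lambda(g\xi)$ times a function of $g_2$, $y_1$ and $|g|$, we may interchange $\varphi(g_1)$ and $|g|^{-n}\hat\varphi(y_2)$.

The first left side is $|C|^{-s-n}\int|g|^{s+n}\lambda(g\xi)\,dg$, taken over the $g$ with $C^{-1}g_1$ and $g_2$ integral. Make the interchange with $\varphi$ the characteristic function of $C\Mat_{n\times 2n}(\O)$. Then $\hat\varphi$ is $|C|^{2n}$ times the characteristic function of $\Mat_{2n\times n}(\O)C^{-1}$, and the first formula follows.

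The second left side is $|C|^{n-s}\int|g|^{s-n}\lambda(g\xi)\,dg$, taken over the $g$ with $y_1C$ and $y_2$ integral. Make the interchange with $\varphi$ the characteristic function of $\Mat_{n\times2n}(\O)$. This gives the second formula.
\end{proof}

\subsection{The Hecke action on $\Pi$}
For $\xi\in\Pi^K$ define
\begin{align*}
E_A(\xi)[\tilde Y,v,r]&=\int_G\Psi_I(g)\,(g\xi)[1,\tilde Y,v,-r]\,dg,\\
E_B(\xi)[\tilde Y,v,r]&=\int_G\Psi_I(wg)\,(g\xi)[\tilde Y,1,v,r]\,dg.
\end{align*}
In each coefficient, the factor that is evaluated at $1$ confines $g$ to a compact set independent of $(\tilde Y,v,r)$. So $E_B(\xi)$ is a Laurent series in $q^s$ with coefficients in $\T_{2n}$. Likewise $E_A(\xi)$ is a Laurent series in $q^{-s}$ with coefficients in the corresponding space formed with $\theta_n^-$.

\begin{proposition}\label{prop GL V}
For every regular $z$ we have
\begin{equation}\label{eq GV}
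\begin{aligned}
J_{R_z}(E_B(\xi))&=|B|^{n-s}\,J_z(L^\vee(-s)\xi),\\
J_{R_{z^*}}(E_A(\xi))&=\pm|A|^{n+s}\,J_z(L(s)\xi),
\end{aligned}
\end{equation}
with a harmless sign. Moreover
\begin{equation}\label{eq feV}
\big(\omega_1(w)\omega_2(w)E_B(\xi)\big)[\tilde Z,v,-rZ]=\varepsilon(Z)\,|Z|^{-s-1/2}\big(\omega_2(w)^{-1}E_A(\xi)\big)[\tilde Z,v,r],
\end{equation}
where $\varepsilon(Z)$ is a root of unity that depends only on the square class of $\det Z$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem GJ} with $C=I$ and with $\lambda$ the evaluation at $[\tilde A,\tilde B,v,r]$. In the first integral replace $g$ by $m(A)^{-1}g$. In the second replace $g$ by $\diag(I,B)g=m(B)^{-1}d(B)g$. By \eqref{eq action},
\begin{align*}
E_A(\xi)[\tilde B\tilde A^{-1},v,-rA^{-1}]&=|A|^{n+s}\,(L(s)\xi)[\tilde A,\tilde B,v,r],\\
E_B(\xi)[(\tilde A\tilde B^{-1})^B,B^{-1}v,r]&=|B|^{n-s}\,(L^\vee(-s)\xi)[\tilde A,\tilde B,v,r].
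\end{align*}
Translate the datum by $h\in\GL_n$ and integrate. The argument of $E_B$ becomes the translate of $(\tilde A\tilde B^{-1},v,rB^{-1})$ by $Bh$. Together with Lemma~\ref{lem signs}(1), this gives \eqref{eq GV}.

Write $\ev$ for evaluation on $\Sc(F^n\times F_n)$. The left side of \eqref{eq feV} is
\[
|Z|^{-(2n-1)/4}\int_G\Psi_I(wg)\,\big(\ell\,m(\tilde Z)w\otimes\ell^-\otimes\ev_{v,-rZ}\,w\big)(g\xi)\,dg.
\]
Replace $g$ by $w^{-1}m(Z)^{-1}g$. Then $\Psi_I(wg)$ becomes $|Z|^{-s}\Psi_I(g)$, and the linear form becomes
\[
\ell\otimes\ell^-w^{-1}m(\tilde Z)^{-1}\otimes|Z|^{-1/2}\ev_{v,-r}.
\]
The maps $\tilde Z\mapsto w^{-1}m(\tilde Z)w$ and $\tilde Z\mapsto1\oplus\tilde Z$ lift the same homomorphism, so they differ by a quadratic character of $\det Z$. Hence $m(\tilde Z)w^{-1}m(\tilde Z)w$ equals $\s(d(Z))$ up to a sign depending on the square class of $\det Z$. The equivariance of $\ell^-$ now gives
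\[
\ell^-w^{-1}m(\tilde Z)^{-1}=\varepsilon(Z)\,\ell^-m(\tilde Z)w^{-1}.
\]
This proves \eqref{eq feV}.
\end{proof}

\subsection{The Hecke action on $\theta_n\otimes\theta_n^-$}
Let $\xi\in(\theta_n\otimes\theta_n^-)^K$, let $\rho=n-\frac12$, and let $\alpha$ be as in \S\ref{ss sections}. For $(v,\bar r)$ with $\bar rv\neq1$ put
\[
C=(I-v\bar r)^{-1},\qquad r=-\bar rC,\qquad\phi(v,\bar r)=\alpha(\bar rv)\,|C|^{-\rho}\,\phi^\circ(v,r).
\]
Then $C=I-vr$. Since $\bar r=-(1-\bar rv)r$, the function $\phi$ lies in $\Sc(F^n\times F_n)$. Define
\begin{align*}
\bar E_A(\xi)[\tilde Y,v,\bar r]&=\phi(v,\bar r)\int_G\Psi_C(g)\,(g\xi)[1,\tilde Y]\,dg,\\
\bar E_B(\xi)[\tilde Y,v,\bar r]&=\phi(v,\bar r)\int_G\Psi_C(wg)\,(g\xi)[\tilde Y,1]\,dg.
\end{align*}
The function $\Psi_C$ is locally constant in $C$. So these are Laurent series with coefficients in the same spaces as before.

\begin{proposition}\label{prop GL W}
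For every regular $z$ with $C=I-vr$ invertible we have
\begin{equation}\label{eq GW}
\begin{aligned}
J_{\bar R_z}(\bar E_B(\xi))&=\pm\alpha(\bar rv)\,|BC^{-1}|^{\rho-s}\,J_z\big((L^\vee(-s)\xi)\otimes\phi^\circ\big),\\
J_{\bar R_{z^*}}(\bar E_A(\xi))&=\pm\alpha(\bar rv)\,|AC^{-1}|^{\rho+s}\,J_z\big((L(s)\xi)\otimes\phi^\circ\big),
\end{aligned}
\end{equation}
with harmless signs. Moreover
\begin{equation}\label{eq feW}
\big(\omega_2(w)\bar E_B(\xi)\big)[\tilde Z,v,\bar r]=\varepsilon(Z)\,|Z|^{-s}\big(\omega_2(w)^{-1}\bar E_A(\xi)\big)[\tilde Z,v,\bar r].
\end{equation}
\end{proposition}

\begin{proof}
Put $\tilde A_0=\tilde A\tilde C^{-1}$, $\tilde B_0=\tilde B\tilde C^{-1}$ and $\tilde Y=\tilde A\tilde B^{-1}$. Then $A_0-B_0=I$, and evaluation at $[\tilde A,\tilde B]$ is $|C|^{-\rho}\lambda\circ m(C)$, where $\lambda$ is evaluation at $[\tilde A_0,\tilde B_0]$. Apply Lemma~\ref{lem GJ} and make the same substitutions as before, with $A_0,B_0$ in place of $A,B$. This gives
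\begin{align*}
\bar E_A(\xi)[\tilde Y^{-1},v,\bar r]&=\alpha(\bar rv)\,|A_0|^{\rho+s}\,(L(s)\xi)[\tilde A,\tilde B]\,\phi^\circ(v,r),\\
\bar E_B(\xi)[\tilde Y^{B_0},v,\bar r]&=\alpha(\bar rv)\,|B_0|^{\rho-s}\,(L^\vee(-s)\xi)[\tilde A,\tilde B]\,\phi^\circ(v,r).
\end{align*}
By density we may assume that $Y$ has distinct eigenvalues. Since $B_0=(Y-I)^{-1}$, property (C3) and the relation $(Y,1-Y)_E=1$ give $\tilde Y^{B_0}=(\det Y,-1)\tilde Y$. Integrating over the orbit and using Lemma~\ref{lem signs}(1), we obtain \eqref{eq GW}. The proof of \eqref{eq feW} is that of \eqref{eq feV}, with $\Psi_C$ in place of $\Psi_I$ and with the factor $\ev$ omitted.
\end{proof}

\section{Comparison of the two sides}\label{sec compare}

We now prove Theorem~\ref{thm main}. Define the gamma factor
\[
\gamma(s)=L(s)L^\vee(-s)^{-1}\in\H((q^{-s})).
\]
Let $\zeta\in\H$ be the characteristic function of $\varpi K$, with Satake transform $t_1\cdots t_{2n}$. Then
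\begin{equation}\label{eq gamma}
\gamma(s)=q^{2ns-n}\,\zeta^{-1}\prod_{i=1}^{2n}\frac{1-q^{1/2-s}t_i}{1-q^{-1/2-s}t_i}.
\end{equation}
The coefficient of $q^{-ks}$ in the logarithm of the product is $k^{-1}(q^{-k/2}-q^{k/2})\sum_it_i^k$. Hence $\zeta^{\pm1}$ and the coefficients of $\gamma(s)$ generate $\H$ as an algebra.

\begin{proposition}\label{prop step}
Let $T\in\H$.
\begin{enumerate}
\item Suppose that $\xi\in\Pi^K$ matches a right $K_V$-invariant $f$. Then $T\xi$ matches $f*b_V(T)$.
\item Suppose that $\xi\in(\theta_n\otimes\theta_n^-)^K$ and that $\xi\otimes\phi^\circ$ matches $f=f_W*1_{K_V}$, with $f_W\in\H_W$. Then $(T\xi)\otimes\phi^\circ$ matches $b_W(T)*f$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each part, the $T$ with the stated property form a subalgebra of $\H$. We check the generators.

In (1) the element $\zeta$ acts through $d(\varpi I)$, which does not change $J_z$, and $b_V(\zeta)=1$. In (2) it multiplies $J_z$ by $(\det AB,\varpi)$. For unramified $W_z$ this symbol is $1$ if $W_z$ is split and $-1$ otherwise, so it equals $b_W(\zeta)$. Thus both parts hold for $\zeta^{\pm1}$.

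We turn to $\gamma(s)$ in part (1). Put
\[
\xi_1=L^\vee(-s)^{-1}\xi,\qquad f_1=f*L_V(-s)^{-1}.
\]
These are polynomials in $q^s$. We apply the constructions of Sections~\ref{sec O} and~\ref{sec GL} to them by linearity over $\mathbb C[q^{\pm s}]$. Since $\xi$ matches $f$, the first lines of \eqref{eq OV} and \eqref{eq GV} show that
\[
E_B(\xi_1)\sim\Phi^V_{-s}[f_1]
\]
coefficient by coefficient. By Proposition~\ref{prop compat},
\[
\omega_1(w)\omega_2(w)E_B(\xi_1)\sim\omega_1(w)\omega_2(w)\Phi^V_{-s}[f_1].
\]

If $(Z,v,r)$ and $(W,Z',u)$ have the same invariant, then so do $(Z,v,-rZ)$ and $(W,Z',\pm Z'u)$. Moreover $|Z|=|Z'|$, and the normalized lift of $Z$ is unchanged because $v$ is unchanged. We may therefore integrate \eqref{eq feV} and Proposition~\ref{prop O}(2) over corresponding orbits. Up to a harmless factor, this gives
\[
\omega_2(w)^{-1}E_A(\xi_1)\sim\Ft_2\Phi^V_s[f_1].
\]
By Proposition~\ref{prop compat} for $\psi^{-1}$, we conclude that $E_A(\xi_1)\sim\Phi_s^V[f_1]$ up to a harmless factor. The second lines of \eqref{eq OV} and \eqref{eq GV} now give
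\begin{equation}\label{eq final}
J_z(\gamma(s)\xi)=\nu(W_z)\,I_z\big(f*b_V(\gamma(s))\big),
\end{equation}
where $\nu$ does not depend on $\xi$, $f$ or $s$.

To determine $\nu$, apply \eqref{eq final} to the unit elements, which match by Proposition~\ref{prop unit}. By \eqref{eq gamma}, the coefficient of $q^{2ns}$ gives $I_z(1_{K_V})=\nu(W_z)I_z(1_{K_V})$. For each unramified $W$ there are regular $z$ with $g_z\in K_V$, since such elements are dense in $\SO(V)$. For these the integral is positive, so $\nu(W)=1$. For the other $W$ the right side of \eqref{eq final} is zero. This proves (1).

For (2) put $\xi_1=L^\vee(-s)^{-1}\xi$ and $f_1=L_W(-s)^{-1}*f$. All relations below hold up to harmless factors. The first lines of \eqref{eq OW} and \eqref{eq GW} give $\bar E_B(\xi_1)\sim\Phi^W_{-s}[f_1]$. Apply Proposition~\ref{prop compat} to $\omega_2(w)$, then \eqref{eq feW} and Proposition~\ref{prop O}(1), and then Proposition~\ref{prop compat} for $\psi^{-1}$. This gives $\bar E_A(\xi_1)\sim\Phi^W_s[f_1]$. Since $\alpha$ is arbitrary, the second lines of \eqref{eq OW} and \eqref{eq GW} yield
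\[
J_z\big((\gamma(s)\xi)\otimes\phi^\circ\big)=\nu'(W_z)\,I_z\big(b_W(\gamma(s))*f\big)
\]
on a dense set of $z$, and hence for all regular $z$. We have already proved (2) for $\zeta^{-1}$. So the coefficient of $q^{2ns}$ for the unit elements again shows that $\nu'(W)=1$ for unramified $W$.
\end{proof}

Start with the unit elements, which match by Proposition~\ref{prop unit}. Apply Proposition~\ref{prop step}(2) with $T=f_2$, and then Proposition~\ref{prop step}(1) with $T=f_1$. We find that $\xi(f_1,f_2)$ matches $b_W(f_2)*b_V(f_1)$. This proves Theorem~\ref{thm main}.

\end{document}
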